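\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Fss}{F\text{-}\mathrm{ss}}
\title{Independence of $\ell$ and purity in Calabi--Yau families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Fontaine's conjecture on independence of $\ell$, together with the weight-monodromy conjecture, for the Galois representations attached to Calabi--Yau pencils over totally real fields. The theorem holds for every fiber over every $p$-adic field, whatever its reduction, and it includes the monodromy operator and the case $\ell=p$. It applies to the part of the cohomology defined by a Picard--Fuchs equation with a rational point of maximally unipotent monodromy, and does not require an algebraic projector onto that part. It also applies to the whole cohomology of Calabi--Yau threefolds with $h^{2,1}=1$ in a family with a totally real point. Fibers over arbitrary number fields therefore give strictly compatible systems, although they are not known to be potentially automorphic.
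\end{abstract}

\section{Introduction}

This paper concerns the bad reduction of varieties which move in a family with small Hodge numbers. Let $F$ be a totally real number field, $S$ a smooth, geometrically connected, quasi-projective $F$-variety, and $f:X\to S$ a smooth projective morphism with geometrically connected fibers. Fix $w\geq0$ and put $\cH_\ell=R^wf_*\Q_\ell$. We consider lisse subsheaves $\cV_\ell\subset\cH_\ell$ of two kinds.

\begin{itemize}
\item[(A)] The Hodge numbers $h^{a,w-a}$ of the fibers are all at most $1$, and $S(F_v)\neq\emptyset$ for every real place $v$ of $F$. We put $\cV_\ell=\cH_\ell$.

\item[(B)] $S$ is a curve and $c$ is an $F$-rational point of the boundary of its smooth compactification. Fix an embedding $F\hookrightarrow\C$ and a point $b\in S(\C)$. Let $N_c$ be the logarithm of the unipotent part of the monodromy around $c$ on $H=H^w(X_b(\C),\Q)$. We assume that for some $n\geq2$
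\begin{itemize}
\item[$\bullet$] $N_c^{n-1}$ has rank one, and
\item[$\bullet$] the translates of its image under $\pi_1(S(\C),b)$ span a subspace $V\subset H$ of dimension $n$.
\end{itemize}
We let $\cV_\ell$ be the subsheaf with stalk $V\otimes\Q_\ell$. It is defined over $F$ by Lemma \ref{basic}.
\end{itemize}

\begin{thm}\label{main}
Assume (A) or (B). Let $K$ be a finite extension of $\Q_p$ with an embedding $F\hookrightarrow K$, and let $x\in S(K)$. There is a Weil--Deligne representation $W_x$ of $K$ over $\Qb$, pure of weight $w$, such that
\[
\WD(\cV_{\ell,x})^{\Fss}\simeq W_x\otimes_{\Qb,\iota}\Qb_\ell
\]
for every prime $\ell$, including $\ell=p$, and every embedding $\iota:\Qb\hookrightarrow\Qb_\ell$.
\end{thm}

Here $\cV_{\ell,x}$ is the stalk at $x$, viewed as a representation of $G_K=\mathrm{Gal}(\bar K/K)$. Its Weil--Deligne representation over $\Qb_\ell$ is Grothendieck's if $\ell\neq p$ and Fontaine's if $\ell=p$. The superscript indicates Frobenius semisimplification. The existence of $W_x$ is the independence of $\ell$ conjectured in \cite{Fo}, in its Frobenius semisimple form, and its purity is the weight-monodromy conjecture.

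Condition (B) holds when $h^{w,0}=1$ and the Picard--Fuchs operator of the holomorphic $w$-form has order $w+1$ and maximally unipotent monodromy at $c$ (Lemma \ref{PF}). This is the geometric situation behind the Calabi--Yau operators of \cite{AESZ}. Condition (A) gives the following statement, in which a Calabi--Yau threefold is a smooth projective threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$.

\begin{cor}\label{CY}
Suppose that the fibers of $f$ are Calabi--Yau threefolds with $h^{2,1}\leq1$ and that $S(F_v)\neq\emptyset$ for all real $v$. Then independence of $\ell$ and the weight-monodromy conjecture hold in all degrees, including for $\ell=p$, for every fiber of $f$ over a finite extension of $\Q_p$.
\end{cor}

In case (A), the theorem was proved by Patrikis and Taylor \cite{PT} for those $x$ which come from a point of $S$ over a totally real field. Their result rests on the potential automorphy theorems of \cite{BLGGT}, and on the purity and local-global compatibility theorems of Taylor--Yoshida \cite{TY} and Caraiani \cite{C1,C2}, the last of which treats $\ell=p$. For a fiber over a general number field, or at a transcendental point of $S(K)$, no automorphic representation is available.

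Geometric methods give the weight-monodromy conjecture for surfaces \cite{RZ}, for $p$-adically uniformized varieties \cite{I2}, for hyper-K\"ahler varieties \cite{IZ}, and for smooth complete intersections in toric varieties \cite{Sch,BKV}. The last class contains the fibers of the Dwork family. Ito \cite{I1} treats threefolds under hypotheses on the special fiber of a semistable model. We make no assumption on the equations of the fibers or on their models. For a Calabi--Yau threefold, the traces of the Weil group are independent of $\ell$ by \cite{O}, so the new part of Corollary \ref{CY} concerns the monodromy operator. In case (B) the traces must be compared as well, even at places of good reduction. Both conjectures remain open for general varieties. Our method needs the Hodge numbers of $\cV_\ell$ to be at most one and the family to be defined over a totally real field.

We prove the theorem by replacing $x$ with a nearby point of $S(K)$ which comes from a totally real field. Results of Kisin \cite{Ki} and Shimizu \cite{Sh3} show that this does not change the Weil--Deligne representation, and a theorem of Moret-Bailly \cite{MB} supplies the point. The use of \cite{MB} to produce totally real points goes back to Taylor \cite{T}. Shimizu \cite{Sh1} combined it with potential automorphy to construct companions of lisse sheaves on arithmetic schemes. In case (B) we must also show that the stalks of the $\cV_\ell$ form a regular compatible system. We deduce this from the behavior of $\cV_\ell$ at $c$, which distinguishes it from the other constituents of $\cH_\ell$ modulo almost every prime and also determines its Hodge--Tate weights.

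Section 2 establishes these properties in case (B). Section 3 contains the facts we need about purity and about Weil--Deligne representations in families. In Section 4 we construct totally real points and treat their stalks. Section 5 completes the proof and gives some consequences.

\section{Calabi--Yau local systems}

We write $\epsilon_\ell$ for the cyclotomic character, and give it Hodge--Tate weight $-1$. Frobenius elements are geometric. A relatively ample line bundle on $X$ gives, by hard Lefschetz and Poincar\'e duality, a perfect $(-1)^w$-symmetric pairing
\begin{equation}\label{pairing}
\langle\ ,\ \rangle:\cH_\ell\times\cH_\ell\to\Q_\ell(-w).
\end{equation}
For the rest of this section we assume (B).

\subsection{Descent and duality}

\begin{lem}\label{basic}
\begin{enumerate}
\item The subspace $V\otimes\Q_\ell$ is stable under $\pi_1(S)$, and so defines a lisse subsheaf $\cV_\ell\subset\cH_\ell$ on $S$.
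\item The sheaf $\cV_\ell\otimes\Qb_\ell$ is geometrically irreducible, and $N_c$ acts on it with a single Jordan block.
\item We have $\cH_\ell=\cV_\ell\oplus\cV_\ell^\perp$, and $N_c^{n-1}$ vanishes on $\cV_\ell^\perp$.
\item The integer $w-n+1$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
The topological fundamental group is dense in $\pi_1(S_{\bar F})$, so the latter preserves $V\otimes\Q_\ell$. Let $D_c\subset\pi_1(S)$ be the decomposition group at $c$ which contains the loop defining $N_c$. Since $c$ is rational, $\pi_1(S)=\pi_1(S_{\bar F})D_c$. For $g\in D_c$ we have $gN_cg^{-1}=\epsilon_\ell(g)N_c$, so $D_c$ preserves the image of $N_c^{n-1}$. As $\pi_1(S_{\bar F})$ is normal, this proves (1).

By \cite[4.2.6]{D1}, $H\otimes\Qb_\ell$ is a direct sum of irreducible representations of $\pi_1(S_{\bar F})$. Each summand is stable under $N_c$, and $N_c^{n-1}$ is nonzero on exactly one of them. That summand contains the image of $N_c^{n-1}$, so it equals $V\otimes\Qb_\ell$. Its dimension is $n$, which gives (2).

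The operator $N_c^{n-1}$ is zero on $\cH_\ell/\cV_\ell$ and nonzero on $\cH_\ell/\cV_\ell^\perp\simeq\cV_\ell^\vee(-w)$. Hence $\cV_\ell\not\subset\cV_\ell^\perp$, and $\cV_\ell\cap\cV_\ell^\perp=0$ by irreducibility. Since $N_c^{n-1}$ maps $\cV_\ell^\perp$ into this intersection, (3) follows.

Choose $e\in V\otimes\Q_\ell$ with $N_c^{n-1}e\neq0$, so that the $N_c^je$ for $0\le j<n$ form a basis. The operator $N_c$ is skew-adjoint, so $N_c^{n-1}e$ is orthogonal to $N_c^je$ for $j\geq1$. By (3) it is not orthogonal to $e$. The identity
\[
\langle e,N_c^{n-1}e\rangle=(-1)^{n-1}\langle N_c^{n-1}e,e\rangle=(-1)^{n-1+w}\langle e,N_c^{n-1}e\rangle
\]
now gives (4).
\end{proof}

The next lemma is a criterion for (B), and its proof does not assume (B).

\begin{lem}\label{PF}
Let $S$ be a curve with an $F$-rational boundary point $c$. Suppose that $w\geq1$ and $h^{w,0}=1$, and that the Picard--Fuchs operator of a nonzero rational section $\omega$ of $f_*\Omega^w_{X/S}$ has order $w+1$ and maximally unipotent monodromy at $c$. Then (B) holds with $n=w+1$.
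\end{lem}

\begin{proof}
The subconnection generated by $\omega$ corresponds to a monodromy-stable subspace $V'\subset H\otimes\C$ of dimension $w+1$ on which $N_c^w\neq0$. In the limit mixed Hodge structure at $c$ \cite{Schm}, the rank of $N_c^w$ is the dimension of $\mathrm{gr}^W_{2w}$. This graded piece has type $(w,w)$, so its dimension is at most $h^{w,0}=1$. Thus $N_c^w$ has rank one and its image lies in $V'$.

The span $V$ of the translates of this image therefore satisfies $V\otimes\C\subset V'$. By semisimplicity $V$ has a monodromy-stable complement, on which $N_c^w$ must vanish. So $N_c^w\neq0$ on $V$, and $\dim V\geq w+1$.
\end{proof}

\subsection{Frobenius polynomials}

Let $\bar S$ be the smooth compactification of $S$. Choose $B\geq1$ such that over $R=\mathcal O_F[1/B]$
\begin{itemize}
\item $\bar S$ extends to a smooth projective curve $\bar\cS$ with geometrically connected fibers,
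\item $\bar S\setminus S$ extends to a divisor $\mathcal D$ which is finite \'etale over $R$, and
\item $f$ extends to a smooth projective morphism to $\cS=\bar\cS\setminus\mathcal D$.
\end{itemize}
Then $\cH_\ell$ is lisse on $\cS[1/\ell]$. The decomposition $\cH_\ell=\cV_\ell\oplus\cV_\ell^\perp$ extends to $\cS[1/\ell]$, because $\pi_1(S)\to\pi_1(\cS[1/\ell])$ is surjective.

\begin{prop}\label{frob}
Let $y$ be a closed point of $\cS$. For $\ell$ different from the residue characteristic of $y$, the polynomial $P_{\ell,y}(T)=\det(1-T\,\mathrm{Frob}_y\mid\cV_\ell)$ lies in $\Q[T]$ and does not depend on $\ell$.
\end{prop}

\begin{proof}
Let $C$ be the fiber of $\cS\to\mathrm{Spec}\,R$ which contains $y$. We also write $c$ for the reduction of $c$. All coefficient primes in this proof are different from the characteristic of $C$.

Since $R$ has generic characteristic zero, $\cH_\ell$ is tamely ramified along $\mathcal D$. By the specialization theorem for tame fundamental groups (see \cite[1.11]{D3}), its geometric monodromy group on $C$ is the same as on $S$, and so is the image of inertia at $c$. Lemma \ref{basic} then shows that $\cV_\ell|_C$ is absolutely irreducible, and that it is the only irreducible constituent of $\cH_\ell|_C\otimes\Qb_\ell$ on which $N_c^{n-1}\neq0$.

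Every constituent $\cE$ is pure of weight $w$. By \cite[1.8.4]{D3}, a Frobenius element at $c$ has weight $w+j$ on the $j$th graded piece of the monodromy filtration of $\cE$. Hence $N_c^{n-1}\neq0$ on $\cE$ if and only if
\begin{equation}\label{low}
\text{a Frobenius element at }c\text{ has an eigenvalue of weight at most }w-n+1\text{ on }\cE.
\end{equation}

Let $\sigma:\Qb_\ell\to\Qb_{\ell'}$ be an isomorphism of fields. By \cite[VII.6]{L}, applied after a constant twist, each constituent $\cE$ has a companion $\cE^\sigma$. This is an irreducible lisse Weil $\Qb_{\ell'}$-sheaf on $C$ whose Frobenius polynomials are obtained from those of $\cE$ by applying $\sigma$. The Frobenius polynomials of $\cH_\ell$ and $\cH_{\ell'}$ are rational and equal \cite[3.3.9]{D3}. So, by the Chebotarev density theorem, the $\cE^\sigma$ are the constituents of $\cH_{\ell'}|_C\otimes\Qb_{\ell'}$.

By \cite[9.8]{D2}, the semisimplified restrictions of $\cE$ and $\cE^\sigma$ to the Weil group at $c$ also correspond under $\sigma$. Thus $\cE$ satisfies (\ref{low}) if and only if $\cE^\sigma$ does, and the companion of $\cV_\ell|_C$ must be $\cV_{\ell'}|_C$. We obtain $\sigma P_{\ell,y}=P_{\ell',y}$ for every $\sigma$. Taking $\ell'=\ell$ shows that the coefficients are fixed by every automorphism of $\Qb_\ell$, and so are rational. Taking $\ell'$ arbitrary finishes the proof.
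\end{proof}

\subsection{Hodge--Tate weights}

The subspace $V$ was defined topologically, so the comparison theorems do not directly give the Hodge--Tate weights of $\cV_\ell$. We compute them near $c$, using two results.
\begin{itemize}
\item The generalized Hodge--Tate weights of a $\Q_\ell$-local system on a smooth, geometrically connected rigid analytic variety over a finite extension of $\Q_\ell$ are the same at all classical points \cite[Theorem 1.1]{Sh2}.
\item Fix a finite extension $E/\Q_\ell$, a rank and a bounded interval. There is an integer $m$ such that any two $G_E$-stable lattices in Hodge--Tate representations of that rank, with weights in that interval, have the same Hodge--Tate weights if they are isomorphic modulo $\ell^m$. This is a theorem of Wintenberger; see \cite[7.1.1]{BC}.
\end{itemize}

\begin{prop}\label{HT}
Let $E$ be a finite extension of $\Q_\ell$ with an embedding $F\hookrightarrow E$, and let $y\in S(E)$. Then the Hodge--Tate weights of $\cV_{\ell,y}$ are $a,a+1,\dots,a+n-1$, where $a=(w-n+1)/2$.
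\end{prop}

\begin{proof}
Every stalk is a subrepresentation of the cohomology of a smooth projective variety, so it is Hodge--Tate with weights in $[0,w]$ by \cite{Fa}. By the first result above, it is enough to find one $y\in S(E)$ with the stated weights.

Choose a lisse $\Z_\ell$-lattice $\mathcal T\subset\cV_\ell$, a local parameter $t$ at $c$, and a compatible system of roots $t^{1/e}$. The subgroup of $G_{E((t))}$ fixing these roots gives a splitting $G_{E((t))}=\hat\Z(1)\rtimes G_E$. Let $T_c$ be the representation of $G_E$ obtained by restricting $\mathcal T$ to $\mathrm{Spec}\,E((t))$ and using this splitting.

The map $N_c:T_c[1/\ell](1)\to T_c[1/\ell]$ is $G_E$-equivariant and has a single Jordan block. If $\chi$ is the character by which $G_E$ acts on $\ker N_c$, then $G_E$ acts on $\ker N_c^{j+1}/\ker N_c^j$ by $\chi\epsilon_\ell^{-j}$ for $0\leq j<n$. The pairing (\ref{pairing}) is perfect on $\cV_\ell$, so $(\det T_c)^2=\epsilon_\ell^{-nw}$. Therefore $(\chi\epsilon_\ell^{a})^{2n}=1$, where $a$ is an integer by Lemma \ref{basic}. So $T_c[1/\ell]$ is an iterated extension of Hodge--Tate characters with the distinct weights $a,\dots,a+n-1$. Such an extension is Hodge--Tate with these weights. By the second result above, it now suffices to find, for any given $m$, a point $y\in S(E)$ with $\mathcal T_y/\ell^m\simeq T_c/\ell^m$.

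Choose $e\geq1$ such that $e\hat\Z(1)$ acts trivially on $\mathcal T/\ell^m$. Over a small Zariski neighborhood of $c$ in $\bar S_E$, let $U$ be the smooth curve $u^e=t$, and let $c'\in U(E)$ be the point $u=0$. The pullback of $\mathcal T/\ell^m$ is unramified at $c'$, so it extends to a finite lisse sheaf $\mathcal G$ on $U$. Since $G_{E((u))}=e\hat\Z(1)\rtimes G_E$, its stalk at $c'$ is $T_c/\ell^m$.

The scheme of isomorphisms between $\mathcal G$ and the pullback of $T_c/\ell^m$ from $\mathrm{Spec}\,E$ is \'etale over $U$ and has an $E$-point above $c'$. By the inverse function theorem, it has an $E$-point above every point of $U(E)$ close to $c'$. Choose such a point different from $c'$, and let $y$ be its image in $S(E)$.
\end{proof}

\section{Weil--Deligne representations}

From now on we allow either (A) or (B). Let $K$ be a finite extension of $\Q_p$ whose residue field has $q$ elements.

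\subsection{Purity}

Let $(W,N)$ be a Weil--Deligne representation of $K$ on which the eigenvalues of a Frobenius lift are $q$-Weil numbers. Write $W_i$ for the sum of the generalized eigenspaces of weight $i$. Following \cite{TY}, we call $W$ \emph{pure of weight $w$} if $N^j:W_{w+j}\to W_{w-j}$ is bijective for all $j\geq0$.

This property is unaffected by Frobenius semisimplification. The functors $W\mapsto W_i$ are exact, so it passes to direct summands and, by the five lemma, to extensions. By \cite[Lemma 1.4(4)]{TY}, a pure Frobenius semisimple Weil--Deligne representation is determined up to isomorphism by its underlying representation of the Weil group.

Potential automorphy only describes the semisimplification of a global representation, whereas local constancy concerns the representation itself. The following lemma lets us pass between the two.

\begin{lem}\label{ss}
Let $L$ be a number field, $v$ a finite place of $L$, and $\rho$ an $\ell$-adic representation of $G_L$ which is de Rham above $\ell$. If $\WD(\rho^{\mathrm{ss}}|_{G_{L_v}})$ is pure of weight $w$, then
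\[
\WD(\rho|_{G_{L_v}})^{\Fss}\simeq\WD(\rho^{\mathrm{ss}}|_{G_{L_v}})^{\Fss}.
\]
\end{lem}

\begin{proof}
Each constituent of $\rho$ is a direct summand of $\rho^{\mathrm{ss}}$, so its Weil--Deligne representation at $v$ is pure of weight $w$. The functor $\WD$ is exact, so $\WD(\rho|_{G_{L_v}})$ is an iterated extension of these and is pure as well. The two sides have the same character on the Weil group, which acts semisimply on both. The uniqueness statement above completes the proof.
\end{proof}

\subsection{Local constancy}

\begin{prop}\label{const}
Fix an embedding $F\hookrightarrow K$, a point $x\in S(K)$ and a prime $\ell$. There is an open neighborhood $\Omega_\ell$ of $x$ in $S(K)$ such that $\WD(\cV_{\ell,y})\simeq\WD(\cV_{\ell,x})$ for all $y\in\Omega_\ell$.
\end{prop}

\begin{proof}
For $\ell\neq p$, Kisin \cite{Ki} proves the stronger statement that the stalks of a lisse $\ell$-adic sheaf at all $K$-points close to $x$ are isomorphic as representations of $G_K$.

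For $\ell=p$ the stalks themselves need not be isomorphic. They are de Rham by \cite{Fa}, so $\cV_p$ is a de Rham local system on the rigid analytic variety $S_K^{\mathrm{an}}$ by \cite{LZ}. We apply \cite[Theorem 1.9]{Sh3} and the discussion preceding it. They give an affinoid neighborhood of $x$ with ring of functions $A\simeq K\langle T_1^{\pm1},\dots,T_r^{\pm1}\rangle$ and a finite extension $K'/K$, which we may take to be Galois, with the following property. If $M$ is the representation of $\mathcal G_A=\mathrm{Gal}(\bar A/A)$ corresponding to $\cV_p$, then $M$ is horizontal semistable over $A'=A\otimes_KK'$. Explicitly, let $B_{\mathrm{st}}^\nabla$ be the horizontal semistable period ring of $A$, and let $K'_0$ be the maximal subfield of $K'$ unramified over $\Q_p$. Then
\[
D=(B_{\mathrm{st}}^\nabla\otimes_{\Q_p}M)^{\mathcal G_{A'}}
\]
is a $(\varphi,N,\mathrm{Gal}(K'/K))$-module over $K'_0$, and the natural map
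\begin{equation}\label{comp}
B_{\mathrm{st}}^\nabla\otimes_{K'_0}D\to B_{\mathrm{st}}^\nabla\otimes_{\Q_p}M
\end{equation}
is an isomorphism.

Let $\Omega_p$ be the set of $K$-points of this affinoid, and let $y\in\Omega_p$. Extend $y:A\to K$ to a $\bar K$-algebra map $\bar A\to\bar K$. The stabilizer in $\mathcal G_A$ of its kernel surjects onto $G_K$, and acts on $M$ through the representation $\cV_{p,y}$. The ring $B_{\mathrm{st}}^\nabla$ is functorial in the completion of $\bar A$ \cite[Section 2]{Sh3}. So we obtain a $K'_0$-algebra map $B_{\mathrm{st}}^\nabla\to B_{\mathrm{st}}$ which commutes with $\varphi$, $N$ and this stabilizer.

Base change of (\ref{comp}) along this map gives an isomorphism
\[
B_{\mathrm{st}}\otimes_{K'_0}D\simeq B_{\mathrm{st}}\otimes_{\Q_p}\cV_{p,y}
\]
compatible with $\varphi$, $N$ and $G_K$. Taking $G_{K'}$-invariants identifies $D$ with $D_{\mathrm{st}}(\cV_{p,y}|_{G_{K'}})$ as a $(\varphi,N,\mathrm{Gal}(K'/K))$-module. The Weil--Deligne representation depends only on this module, and not on the Hodge filtration \cite{Fo}. It is therefore the same for all $y\in\Omega_p$.
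\end{proof}

\section{Totally real points}

In both cases $S(F_v)\neq\emptyset$ for all real places $v$. In case (A) this is a hypothesis. In case (B) it holds because $\bar S(F_v)$ is a one-dimensional manifold containing $c$.

\begin{lem}\label{approx}
Let $K$ be a finite extension of $\Q_p$ with an embedding $F\hookrightarrow K$, and let $\Omega\subset S(K)$ be open and nonempty. There are
\begin{itemize}
\item a finite totally real extension $F'/F$,
\item a place $v'$ of $F'$ and an $F$-linear topological isomorphism $F'_{v'}\simeq K$, and
\item a point $s\in S(F')$ whose image in $S(K)$ lies in $\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v$ be the place of $F$ induced by the embedding, and write $K=F_v[T]/(g)$ with $g$ monic of degree $d$. By weak approximation, choose a monic $g_1\in F[T]$ of degree $d$ which is close to $g$ at $v$ and close to $\prod_{i=1}^d(T-i)$ at every real place. By Krasner's lemma, $F_1=F[T]/(g_1)$ is a field with a single place $v_1$ above $v$, and $F_{1,v_1}\simeq K$ over $F_v$. The condition at the real places makes $F_1$ totally real.

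We use Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB} in the following form. Let $Z$ be a smooth, geometrically connected variety over a number field $F_1$. Let $\Sigma$ be a finite set of places, and for $u\in\Sigma$ let $U_u\subset Z(F_{1,u})$ be open and nonempty. Then there are a finite extension $F'/F_1$ in which every $u\in\Sigma$ splits completely, and a point of $Z(F')$ which lies in $U_u$ at every place above each $u\in\Sigma$.

Take $Z=S_{F_1}$, and let $\Sigma$ consist of $v_1$ and the real places. Put $U_{v_1}=\Omega$, and $U_u=S(F_{1,u})$ for $u$ real. The resulting field $F'$ is totally real, and any place $v'$ above $v_1$ has the required properties.
\end{proof}

We recall the result of Patrikis and Taylor in the case of rational coefficients.

\begin{thm}[{\cite[Corollary 2.2]{PT}}]\label{PT}
Let $F'$ be a totally real field and $\Sigma$ a finite set of finite places of $F'$. For each prime $\ell$ let $r_\ell:G_{F'}\to GL_n(\Qb_\ell)$ be a continuous semisimple representation. Suppose that:
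\begin{enumerate}
\item for $v\notin\Sigma$ with $v\nmid\ell$, the representation $r_\ell$ is unramified at $v$, the characteristic polynomial of $r_\ell(\mathrm{Frob}_v)$ is rational and independent of $\ell$, and its roots are Weil numbers of weight $w$;
\item for $v\mid\ell$, the representation $r_\ell$ is de Rham at $v$, and crystalline if $v\notin\Sigma$;
\item there is a set of $n$ distinct integers which is the set of Hodge--Tate weights of every $r_\ell$ at every embedding $F'\hookrightarrow\Qb_\ell$;
\item each $r_\ell$ carries a perfect $(-1)^w$-symmetric pairing with multiplier $\epsilon_\ell^{-w}$.
\end{enumerate}
Then for every finite place $v$ of $F'$ there is a Weil--Deligne representation $W_v$ over $\Qb$, pure of weight $w$, such that $\WD(r_\ell|_{G_{F'_v}})^{\Fss}\simeq W_v\otimes_{\Qb,\iota}\Qb_\ell$ for all $\ell$ and all $\iota:\Qb\hookrightarrow\Qb_\ell$.
\end{thm}

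In the terminology of \cite{PT}, conditions (1)--(3) give a pure and regular weakly compatible system. Condition (4) makes it polarized and totally odd, since it is symplectic with totally odd multiplier for $w$ odd, and orthogonal with totally even multiplier for $w$ even. The conclusion includes the places $v\mid\ell$, where it depends on \cite[Theorem 1.1]{C2}.

\begin{prop}\label{real}
Let $F'/F$ be finite and totally real, let $s\in S(F')$, and let $v$ be a finite place of $F'$. Then Theorem \ref{main} holds for the image of $s$ in $S(F'_v)$.
\end{prop}

\begin{proof}
Let $\rho_\ell=\cV_{\ell,s}\otimes\Qb_\ell$, which is a subrepresentation of $H^w(X_{s,\bar F},\Qb_\ell)$, and let $r_\ell=\rho_\ell^{\mathrm{ss}}$. Choose $\Sigma$ so that $X_s$ has good reduction outside $\Sigma$. In case (B), enlarge $\Sigma$ so that it contains the places dividing $B$ and $s$ extends to a point of $\cS$ over the $\Sigma$-integers of $F'$. We check the hypotheses of Theorem \ref{PT}.

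Condition (2) follows from \cite{Fa}. The statements in (1) about ramification and weights follow from smooth proper base change and \cite[3.3.9]{D3}. In case (A), the rest of (1) also follows from \cite[3.3.9]{D3}, and (3) follows from the Hodge--Tate decomposition. In case (B) we use Propositions \ref{frob} and \ref{HT} instead.

The pairing (\ref{pairing}) is perfect on $\rho_\ell$; in case (B) this is Lemma \ref{basic}(3). To obtain a pairing of the same kind on $r_\ell$, we use induction on the dimension. An irreducible subrepresentation $U\subset\rho_\ell$ is either nondegenerate or isotropic. In the first case $\rho_\ell=U\oplus U^\perp$, and we apply the inductive hypothesis to $U^\perp$. In the second case
\[
r_\ell\simeq\bigl(U\oplus U^\vee(-w)\bigr)\oplus(U^\perp/U)^{\mathrm{ss}}.
\]
We put the hyperbolic pairing of sign $(-1)^w$ on the first summand and apply the inductive hypothesis to $U^\perp/U$. This proves (4).

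Theorem \ref{PT} now gives the assertion for the $r_\ell$, and Lemma \ref{ss} transfers it to the $\rho_\ell$.
\end{proof}

\section{Proof of the main theorem}

The neighborhoods in Proposition \ref{const} depend on $\ell$, so we compare the primes two at a time.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a prime $\ell_0$ and an embedding $\iota_0:\Qb\hookrightarrow\Qb_{\ell_0}$. Given a prime $\ell$, apply Lemma \ref{approx} to the neighborhood $\Omega_\ell\cap\Omega_{\ell_0}$ of $x$. We obtain a point $y$ of this neighborhood which comes from a totally real field with completion $K$.

By Proposition \ref{real}, the theorem holds at $y$. Let $W^{(\ell)}$ be the resulting Weil--Deligne representation of $K$ over $\Qb$, which is pure of weight $w$. Proposition \ref{const} gives
\[
\WD(\cV_{\ell,x})^{\Fss}\simeq W^{(\ell)}\otimes_{\Qb,\iota}\Qb_\ell\quad\text{for every }\iota,
\qquad
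\WD(\cV_{\ell_0,x})^{\Fss}\simeq W^{(\ell)}\otimes_{\Qb,\iota_0}\Qb_{\ell_0}.
\]
The second isomorphism shows that all the $W^{(\ell)}$ become isomorphic after extending scalars along $\iota_0$.

They are then isomorphic over $\Qb$. Indeed, the homomorphisms between two of them form a $\Qb$-vector space whose formation commutes with extension of scalars. The determinant is a nonzero polynomial on this space, so it does not vanish at some $\Qb$-point. We may therefore take $W_x=W^{(\ell_0)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CY}]
Let $Y=X_x$. Condition (A) holds for $w=3$, so Theorem \ref{main} applies to $H^3$. The groups $H^1$ and $H^5$ vanish, and $H^0$ and $H^6$ are $\Q_\ell$ and $\Q_\ell(-3)$. Since $h^{2,0}=0$, the Lefschetz theorem on $(1,1)$-classes gives
\[
H^2(Y_{\bar K},\Q_\ell)=\mathrm{NS}(Y_{\bar K})\otimes\Q_\ell(-1).
\]
This is a Tate twist of a rational representation with finite image which does not depend on $\ell$. Both assertions follow for $H^2$, and by duality for $H^4$.
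\end{proof}

We end with some consequences for fibers over arbitrary number fields.

\begin{cor}
Assume (A) or (B). Let $L$ be any finite extension of $F$, let $s\in S(L)$, and put $V_\ell=\cV_{\ell,s}$. Let $v$ be a place of $L$ above $p$.
\begin{enumerate}
\item The $V_\ell$ form a strictly compatible system, pure of weight $w$ at every finite place. In particular the local $L$-factor and the conductor at $v$ do not depend on $\ell$.
\item If $V_\ell$ is unramified at $v$ for one $\ell\neq p$, then it is unramified at $v$ for all $\ell\neq p$. This happens if and only if $V_p$ is crystalline at $v$.
\item Suppose that $w=2r-1$. Then $H^1(L_v,V_\ell(r))=0$ for $\ell\neq p$, and the Bloch--Kato subspaces $H^1_e$, $H^1_f$ and $H^1_g$ of $H^1(L_v,V_p(r))$ coincide.
\end{enumerate}
\end{cor}

\begin{proof}
Let $x$ be the image of $s$ in $S(L_v)$. Part (1) follows by applying Theorem \ref{main} at every $v$. Each condition in (2) says that inertia acts trivially on $W_x$ and that $N=0$.

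For (3), put $U_\ell=V_\ell(r)$. Then $U_\ell\simeq U_\ell^\vee(1)$, and $\WD(U_\ell|_{G_{L_v}})$ is pure of weight $-1$. So the weights on $\ker N$ are at most $-1$, and $1$ is not an eigenvalue of Frobenius on $\ker N$. For $\ell\neq p$ this gives $H^0(L_v,U_\ell)=0$. Local duality then gives $H^2(L_v,U_\ell)=0$, and $H^1$ vanishes by the Euler characteristic formula. For $\ell=p$ it shows that $1-\varphi$ is bijective on $D_{\mathrm{cris}}(U_p|_{G_{L_v}})$, so $H^1_e=H^1_f$ by \cite[3.8.4]{BK}. Taking annihilators under local duality \cite[3.8]{BK} gives $H^1_g=H^1_f$.
\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[AESZ]{AESZ} Almkvist, G., van Enckevort, C., van Straten, D. and Zudilin, W.: Tables of Calabi--Yau equations, arXiv:math/0507430.

\bibitem[BLGGT]{BLGGT} Barnet-Lamb, T., Gee, T., Geraghty, D. and Taylor, R.: Potential automorphy and change of weight, Ann. of Math. 179 (2014), 501--609.

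\bibitem[BC]{BC} Berger, L. and Colmez, P.: Familles de repr\'esentations de de Rham et monodromie $p$-adique, Ast\'erisque 319 (2008), 303--337.

\bibitem[BKV]{BKV} Binda, F., Kato, H. and Vezzani, A.: On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties, arXiv:2207.00369.

\bibitem[BK]{BK} Bloch, S. and Kato, K.: $L$-functions and Tamagawa numbers of motives, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem[C1]{C1} Caraiani, A.: Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. 161 (2012), 2311--2413.

\bibitem[C2]{C2} Caraiani, A.: Monodromy and local-global compatibility for $l=p$, Algebra Number Theory 8 (2014), 1597--1646.

\bibitem[D1]{D1} Deligne, P.: Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[D2]{D2} Deligne, P.: Les constantes des \'equations fonctionnelles des fonctions $L$, Lecture Notes in Math. 349, Springer, 1973, 501--597.

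\bibitem[D3]{D3} Deligne, P.: La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[Fa]{Fa} Faltings, G.: Crystalline cohomology and $p$-adic Galois representations, Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25--80.

\bibitem[Fo]{Fo} Fontaine, J.-M.: Repr\'esentations $\ell$-adiques potentiellement semi-stables, Ast\'erisque 223 (1994), 321--347.

\bibitem[IZ]{IZ} Ito, K. and Zou, H.: Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties, arXiv:2610.07890.

\bibitem[I1]{I1} Ito, T.: Weight-monodromy conjecture for certain threefolds in mixed characteristic, Int. Math. Res. Not. (2004), 69--87.

\bibitem[I2]{I2} Ito, T.: Weight-monodromy conjecture for $p$-adically uniformized varieties, Invent. Math. 159 (2005), 607--656.

\bibitem[Ki]{Ki} Kisin, M.: Local constancy in $p$-adic families of Galois representations, Math. Z. 230 (1999), 569--593.

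\bibitem[L]{L} Lafforgue, L.: Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002), 1--241.

\bibitem[LZ]{LZ} Liu, R. and Zhu, X.: Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems, Invent. Math. 207 (2017), 291--343.

\bibitem[MB]{MB} Moret-Bailly, L.: Groupes de Picard et probl\`emes de Skolem II, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem[O]{O} Ochiai, T.: $l$-independence of the trace of monodromy, Math. Ann. 315 (1999), 321--340.

\bibitem[PT]{PT} Patrikis, S. and Taylor, R.: Automorphy and irreducibility of some $l$-adic representations, Compos. Math. 151 (2015), 207--229; numbering as in arXiv:1307.1640.

\bibitem[RZ]{RZ} Rapoport, M. and Zink, T.: \"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik, Invent. Math. 68 (1982), 21--101.

\bibitem[Schm]{Schm} Schmid, W.: Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973), 211--319.

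\bibitem[Sch]{Sch} Scholze, P.: Perfectoid spaces, Publ. Math. IH\'ES 116 (2012), 245--313.

\bibitem[Sh1]{Sh1} Shimizu, K.: Existence of compatible systems of lisse sheaves on arithmetic schemes, Algebra Number Theory 11 (2017), 181--211.

\bibitem[Sh2]{Sh2} Shimizu, K.: Constancy of generalized Hodge--Tate weights of a local system, Compos. Math. 154 (2018), 2606--2642.

\bibitem[Sh3]{Sh3} Shimizu, K.: A $p$-adic monodromy theorem for de Rham local systems, Compos. Math. 158 (2022), 2157--2205; numbering as in arXiv:2003.10951.

\bibitem[T]{T} Taylor, R.: Remarks on a conjecture of Fontaine and Mazur, J. Inst. Math. Jussieu 1 (2002), 125--143.

\bibitem[TY]{TY} Taylor, R. and Yoshida, T.: Compatibility of local and global Langlands correspondences, J. Amer. Math. Soc. 20 (2007), 467--493.
\end{thebibliography}
\end{document}
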